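# Solutions of Word Equations over Coxeter Groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $(W,S)$ be a Coxeter system of finite rank. We show that every solvable system of equations and inequations over $W$ has a solution whose length is bounded by a computable function of the system and the Coxeter matrix. Recognizable constraints and constraints in standard parabolic subgroups are allowed.

As a consequence, the existential theory of every Coxeter group is decidable, and one algorithm serves all Coxeter matrices. The same holds for subgroups of finite index.

## 1 Introduction

Right-angled Coxeter groups are free partially commutative groups, and their equations are well understood: Diekert, Jeż, Kufleitner, and Thumm [15] describe all solutions by a finite automaton whose labels are endomorphisms. Once braid relations are admitted, much less is known. The word problem and the conjugacy problem [24] are decidable in every Coxeter group. To our knowledge, it has been open whether the same is true for systems of equations.

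Our main contribution is a positive answer. It covers all Coxeter groups, it allows inequations and constraints, and it is uniform in the group.

The method resembles that of [15]. There, every letter carries a set of resources, and these sets are treated one at a time. At the stage of a set $T$, the part of the solution belonging to $T$ behaves like a word. Its factors are compressed into fresh letters, and only letters tied to a visible position of the equation must be kept. We use the support of an element in $S$ as its resource set. The main work is to make the $T$-part behave like a word, because this is no longer forced by the defining relations.

### 1.1 Related work

Makanin [25] solved equations in free groups. Compression entered the subject with Plandowski and Rytter [28], and Jeż [22] turned it into the recompression technique. Diekert and Elder [14] extended recompression to twisted equations. Their theorem is the only result on word equations that we use.

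The existential theory was known to be decidable for the following Coxeter groups:

- right-angled groups [15, 16], building on [17];
- word hyperbolic groups [12];
- affine groups and, more generally, groups that are virtually direct products of abelian and hyperbolic groups [9].

Dahmani [10] treats torsion-free groups that are hyperbolic relative to virtually abelian subgroups.

Every Coxeter group virtually embeds in a right-angled Artin group [20], but this does not help directly: already $F_2\times F_2$ has finitely generated subgroups with undecidable conjugacy problem. Moreover, the action on the Niblo–Reeves cube complex [27] is not cocompact when $W$ has an irreducible affine parabolic subgroup of rank at least three [8]. A simple example is the path on seven vertices with all labels $4$. It is not right-angled, hyperbolic, or affine, and its action is not cocompact.

We borrow several further ideas, and prove the versions we need.

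- Lemma 6 is the Hilbert basis method of [2, 21].
- Lemma 7(2) comes from the theory of the imaginary cone, see Fu [19].
- Lemmas 8 and 9 play the role of Caprace's results on grids of walls [7]. The coloring of roots appears in [18].
- Propositions 12 and 13 have analogues for right-angled Artin groups [23].
- Lemma 17 is a form of the canonical representatives and slices of Rips and Sela [29]. See [12] for torsion and [11] for a graph that is not locally finite.
- Lemma 20 imitates the use of subsurface projections in [26].

### 1.2 Reading the paper

The results are stated in Section 4. A reader coming from word equations may accept Propositions 12 and 13 and Lemmas 14 and 15, and continue with Section 7. The affine groups, which obstruct the cubical approach, take only one paragraph in Section 7.1.

### 1.3 An application for subgroups of finite index

**Theorem** (Corollary 5). *The existential theory of every subgroup of finite index in a Coxeter group is decidable. Commutator length is computable in these groups.*

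This includes all Dyer groups, which are such subgroups by Soergel [30].

## 2 Preliminaries

### 2.1 Coxeter groups

We refer to [1, 3] for the facts below. The set $S$ is finite, and $\ell$ denotes word length. Elements of $W$ are also called *chambers*. For $J\subseteq S$ we let $W_J=\langle J\rangle$. Its conjugates are *parabolic* of rank $|J|$, and its cosets $wW_J$ are *residues*. We call $J$ *spherical* if $W_J$ is finite. By $J^\perp$ we denote the set of $s\in S\setminus J$ that commute with all of $J$.

**(F1)** Intersections of parabolic subgroups are parabolic. Hence every subset $X$ has a parabolic closure $\mathrm{Pc}(X)$. If $P\subseteq Q$ are parabolic, then $P$ is parabolic in $Q$, and $P=Q$ if the ranks agree.

**(F2)** Every finite subgroup is conjugate into a spherical $W_J$. The group $W$ is residually finite.

**(F3)** (Deodhar [13]; see also [24].) If $J$ has no spherical component, then the normalizer of $W_J$ is $W_J\times W_{J^\perp}$, and $W_J$ is not conjugate to any $W_K$ with $K\neq J$.

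### 2.2 Roots and galleries

The group $W$ acts faithfully on a real vector space $V$ with basis $(\alpha_s)_{s\in S}$. It preserves the form $B(\alpha_s,\alpha_t)=-\cos(\pi/m_{st})$. The *roots* are the vectors $w\alpha_s$. Each root $\alpha$ is positive or negative and defines a reflection $r_\alpha$. Each element of $W$ changes the sign of only finitely many roots. For a parabolic subgroup $P=wW_Jw^{-1}$, we have $r_\alpha\in P$ if and only if $\alpha$ lies in $V_P=w\,\mathrm{span}\{\alpha_s\mid s\in J\}$.

We identify $\alpha$ with the set of chambers $\{w\mid w^{-1}\alpha>0\}$, and say that $\alpha$ *misses* the other chambers. Let $\Phi(u,v)$ be the finite set of roots that contain $u$ and miss $v$.

**(F4)** [6] Let $\alpha\ne\pm\beta$. We have $|B(\alpha,\beta)|<1$ if and only if $r_\alpha r_\beta$ has finite order, if and only if all four sets $\pm\alpha\cap\pm\beta$ are nonempty. In this case the roots *cross*. We have $B(\alpha,\beta)\ge1$ if and only if one root contains the other. In this case they are *nested*. Two roots in $\Phi(u,v)$ cross or are nested. By (F2), the values of $B$ on crossing pairs lie in a computable finite set.

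**(F5)** Write $w=\pi_T(w)w'$ with $\pi_T(w)\in W_T$ and $w'$ shortest in $W_Tw$. The roots separating $\pi_T(u)$ from $\pi_T(v)$ are the roots of $W_T$ that separate $u$ from $v$.

**(F6)** Chambers correspond to simplicial cones in the Tits cone in $V^*$. The stabilizer of a point is parabolic, and the chambers around the point form a residue. The interior of the Tits cone is convex and consists of the points with finite stabilizer. A segment in the interior meets only finitely many faces.

A *minimal gallery* $c_0,\dots,c_l$ is the sequence of prefixes of a reduced word, translated by $c_0$. Its roots are the elements of $\Phi(c_0,c_l)$, ordered as they are passed. It is *full* if the word contains every $s\in S$. In that case its roots span $V$ and their reflections generate $W$. Otherwise the reflections lie in a proper parabolic subgroup.

### 2.3 Hyperbolic graphs

We write $(u|v)_p=\frac12(d(p,u)+d(p,v)-d(u,v))$.

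**(H1)** [4, Prop. 3.1] Let a connected graph have a chosen path $\gamma(u,v)$ for each pair of vertices. Suppose that $\gamma(u,v)$ has diameter at most $h$ when $d(u,v)\le1$, and that $\gamma(u,v)$ always lies in the $h$-neighborhood of $\gamma(u,w)\cup\gamma(w,v)$. Then the graph is hyperbolic, and each $\gamma(u,v)$ is at bounded Hausdorff distance from every geodesic from $u$ to $v$. The constants are computable from $h$.

**(H2)** [5, proof of III.H.3.21] Let $\varrho_p(u,v)$ be the infimum of $\sum_i e^{-\varepsilon(u_{i-1}|u_i)_p}$ over all sequences $u=u_0,\dots,u_k=v$ with $k\geq1$. It is symmetric and satisfies the triangle inequality. If $\varepsilon>0$ is small in terms of the hyperbolicity constant, then
$$\tfrac12e^{-\varepsilon(u|v)_p}\le\varrho_p(u,v)\le e^{-\varepsilon(u|v)_p}.$$

### 2.4 EDT0L sets and twisted word equations

A set of $k$-tuples of words over $A$ is *EDT0L* if it has the form $\{(h(d_1),\dots,h(d_k))\}$. Here the $d_i$ are letters of a finite alphabet $C\supseteq A$, and $h=h_1\circ\dots\circ h_t$ runs over the accepting paths of an NFA labeled by endomorphisms of $C^*$. Rational sets of tuples are effectively EDT0L.

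Let $A$ have an involution $a\mapsto\bar a$ without fixed points, extended to words by reversal. Let a finite group $H$ permute $A$, commuting with the involution. A *twisted equation* is an equality between two words in letters of $A$ and symbols $\varphi(X)$, $\varphi(\bar X)$, where $X$ is an unknown and $\varphi\in H$.

**Theorem 1** (Diekert and Elder [14]). *Given a finite system of twisted equations and a regular constraint for each unknown, one can construct an EDT0L description of the set of all solutions.*

## 3 Equations in Coxeter groups

A *system* consists of a finite set $\mathcal X$ of variables, a *support* $\mathrm{supp}(X)\subseteq S$ for each variable, and a finite set of *relators*, which are words over $\mathcal X^{\pm1}$. Its *size* is $|\mathcal X|$ plus the total length of the relators. A *solution* is a map $\sigma$ with $\sigma(X)\in W_{\mathrm{supp}(X)}$ that sends every relator to $1$.

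We fix a homomorphism $\mu$ from $W$ onto a finite group $H$ whose kernel $W_0$ is torsion-free. It will take care of constants and recognizable constraints.

Inequations are handled by a *test*. This is a polynomial $F$, with arbitrary real coefficients, in the entries of the matrices $\sigma(X)\in\mathrm{GL}(V)$. These matrices have determinant $\pm1$, so the entries of their inverses are polynomials too. If $F(\sigma)\neq0$, we say that $\sigma'$ *imitates* $\sigma$ if $\mu\sigma'=\mu\sigma$ and $F(\sigma')\ne0$.

**Convention 2.** A quantity is *bounded* if it is at most a computable function of the Coxeter matrix, of $\mu$, and of the parameter $n$ of the statement at hand. Bounds never depend on $\sigma$ or on the coefficients of $F$. When we work in a subgroup $W_T$, we restrict $\mu$ and use the roots of $W_T$. Tests still refer to the matrices of the ambient group.

## 4 The main results of the paper

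**Theorem 3.** *Given a Coxeter matrix, $\mu$, and $n$, one can compute a number $M$ with the following property. Let $\sigma$ solve a system of size at most $n$, and let $F$ be a test of degree at most $n$ with $F(\sigma)\neq0$. Then some solution $\sigma'$ imitates $\sigma$ and satisfies $\ell(\sigma'(X))\le M$ for all $X$.*

**Corollary 4.** *The following problem is decidable.*

**Input:** *A Coxeter matrix, a homomorphism $\mu'$ from $W$ to a finite group, and an existential sentence. The sentence is a Boolean combination of atoms $w=1$, $w\in W_J$, and $\mu'(w)=f$, where $w$ is a word in variables and constants.*

**Question:** *Is the sentence true in $W$?*

*Proof.* By (F2) we can search for a finite quotient $\mu$ that refines $\mu'$ and is injective on all spherical $W_J$. Its kernel is torsion-free. We may assume that the sentence is a conjunction of atoms and negated atoms.

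Replace each generator $s$ by a variable of support $\{s\}$. Its value is determined by its image under $\mu$. An atom $w=1$ becomes a relator. An atom $w\in W_J$ becomes a relator $wY^{-1}$, where $Y$ is fresh and has support $J$.

By (F6), $W_J$ is the stabilizer of some $\xi_J\in V^*$. So $w\notin W_J$ means $\|w\xi_J-\xi_J\|^2\neq0$, and $w\neq1$ is the case $J=\emptyset$. Let $F$ be the product of these polynomials.

By Theorem 3, a true sentence has a witness of computably bounded length. We try all candidates. ∎

**Corollary 5.** *The existential theory of every subgroup $G$ of finite index in $W$ is decidable, and commutator length in $G$ is computable.*

*Proof.* Membership in $G$ is a condition on the image in a finite quotient. For $g\in[G,G]$, test the equations $g=[X_1,Y_1]\cdots[X_k,Y_k]$ for $k=0,1,2,\dots$ ∎

## 5 Preparing the proof of Theorem 3

The automaton of endomorphisms gives us more than satisfiability. It provides short solutions that pass a given test.

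**Lemma 6.** *Given an EDT0L set $\mathcal L$ of $k$-tuples over $A$ and numbers $e,D$, one can compute $M$ with the following property. Let $\omega$ be a monoid homomorphism from $A^*$ to real $e\times e$ matrices, and let $F$ have degree at most $D$. If $F(\omega(w_1),\dots,\omega(w_k))\ne0$ for some tuple in $\mathcal L$, then this holds for a tuple in $\mathcal L$ with all $|w_i|\le M$.*

*Proof.* Let $R$ be the polynomial ring over $\mathbb Q$ with indeterminates for the coefficients of $F$ and for the entries of one matrix per letter of $C$. An endomorphism $h$ of $C^*$ induces an endomorphism $h_*$ of $R$. Put $f=F(d_1,\dots,d_k)\in R$.

For a state $q$, let $I_q^j$ be the ideal generated by all $h_*(f)$ such that $h$ labels a path of length at most $j$ from $q$ to a final state. Then $I_q^{j+1}$ is generated by $I_q^j$ and the sets $h_*(I^j_{q'})$ for the transitions $q\xrightarrow{h}q'$. So if $I_q^{j+1}=I_q^j$ for all $q$, the ideals stay constant from $j$ on.

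Such a $j$ exists by Hilbert's basis theorem, and Gröbner bases find it. If a specialization annihilates the polynomials of all accepting paths of length at most $j$, then it annihilates those of all accepting paths. ∎

There are only finitely many automata, or twisted systems, of a given size. So Lemma 6 yields a bounded $M$ whenever these data are bounded.

## 6 The graph of proper residues

Let $\Gamma$ be the graph on $W$ in which distinct chambers are adjacent if they lie in a common residue $wW_J$ with $J\neq S$. Let $d$ be its metric, and put $\|w\|=d(1,w)$. For the group $W_T$ we write $\|w\|_T$.

**Throughout this section, $W$ is irreducible, infinite, and not affine.**

### 6.1 Nested and crossing roots

**Lemma 7.** *Let $\alpha\neq\alpha'$ be nested roots, and put $\nu=\alpha-\alpha'$.*

1. *If $P$ is parabolic and $\nu\in V_P$, then $\alpha\in V_P$.*
2. *The roots orthogonal to $\nu$ belong to one proper parabolic subgroup.*

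*Proof.* Put $c=B(\alpha,\alpha')\ge1$.

(1) We may assume $P=W_J$. Define pairwise distinct roots $\beta_i$, $i\in\mathbb Z$, by $\beta_0=\alpha'$, $\beta_1=\alpha$, and
$$\beta_{i+1}=2c\beta_i-\beta_{i-1}=-r_{\beta_i}\beta_{i-1}.$$
We have $r_{\beta_0}\beta_i=-\beta_{-i}$, and $r_{\beta_0}$ changes only finitely many signs. So the $\beta_i$ do not all have the same sign. After exchanging $\alpha$ and $\alpha'$ if necessary, $\beta_k>0>\beta_{k-1}$ for some $k$.

The differences $\nu_i=\beta_i-\beta_{i-1}$ satisfy $\nu_{i+1}=\nu_i+2(c-1)\beta_i$. By induction in both directions, $\nu_i\ge\nu_k$ holds coefficientwise for all $i$. If $\nu_1\in V_P$, it follows that $\beta_k,\beta_{k-1}\in V_P$. Hence all $\beta_i$ lie in $V_P$.

(2) Only finitely many positive roots have coefficient sum below a given number. Indeed, a non-simple positive root $\beta$ has $B(\beta,\alpha_s)>0$ for some $s$. By (F4), applying $s$ lowers the sum by at least a fixed positive amount.

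Say $\alpha'\subsetneq\alpha$. Among the $w$ with $w\alpha>0>w\alpha'$, choose one that minimizes the coefficient sum of $w\nu$. Write $w\nu=\beta+\beta'$ with $\beta=w\alpha$ and $\beta'=-w\alpha'$.

Suppose that $B(w\nu,\alpha_s)>0$. Since $B(w\nu,\beta)=B(w\nu,\beta')=1-c\le0$, the root $\alpha_s$ is neither $\beta$ nor $\beta'$. So $s$ keeps both roots positive and lowers the sum, a contradiction. Thus $B(w\nu,\alpha_s)\le0$ for all $s$.

Consequently every root orthogonal to $w\nu$ is supported on $J=\{s\mid B(w\nu,\alpha_s)=0\}$. If $J=S$, then the radical of $B$ contains a nonzero nonnegative vector. By Perron–Frobenius, $W$ would be affine. ∎

**Lemma 8.** *There is a bounded $N$ with the following property. Let $X$ be a set of roots, and let $Y\subseteq\Phi(u,v)$ consist of at least $N$ roots, each crossing every root of $X$. Then $Y$ contains nested roots $\beta\ne\beta'$ with $\beta-\beta'$ orthogonal to $X$. In particular, $X$ belongs to a proper parabolic subgroup.*

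*Proof.* Let $B$ take at most $q$ values on crossing pairs. A set of pairwise crossing roots has at most $(q+1)^{|S|}$ elements. To see this, choose a basis of its span inside the set. Two members with the same products against this basis would have product $1$ with each other.

In the same way, the roots of $Y$ induce at most $q^{|S|}$ linear forms on the span of $X$. If $N>(q+1)^{2|S|}$, then two roots of $Y$ induce the same form and do not cross. The last assertion is Lemma 7(2). ∎

### 6.2 Projecting to a gallery

Fix a minimal gallery $\gamma=(c_0,\dots,c_l)$. For a chamber $z$, let $I(z)$ be the set of roots of $\gamma$ that miss $z$. The next lemma says that $I(z)$ is almost an initial segment.

**Lemma 9.** *There are no $|S|N$ consecutive full subgalleries of $\gamma$ that are preceded by $N$ roots outside $I(z)$ and followed by $N$ roots in $I(z)$.*

*Proof.* Suppose there are, and let $c_t$ be an endpoint of one of them. Let $X_t$ be the set of roots before $c_t$ that are outside $I(z)$. Let $Y_t$ be the set of roots after $c_t$ that are in $I(z)$. Every root of $X_t$ crosses every root of $Y_t$, as witnessed by $c_0,c_t,c_l,z$.

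Let $Y'_t$ consist of those $\beta\in Y_t$ that have a *partner*: a root $\beta'\in Y_t\setminus\{\beta\}$, nested with $\beta$, such that $\beta-\beta'$ is orthogonal to $X_t$. By Lemma 8, $|Y_t\setminus Y_t'|<N$. Put $Q_t=\mathrm{Pc}\{r_\beta\mid\beta\in Y'_t\}$. This group is nontrivial. It is proper by Lemma 8, applied with the roles of $X_t$ and $Y_t$ exchanged. It decreases as $t$ grows.

For $\alpha\in X_t$, the reflection $r_\alpha$ fixes all differences of partners. By Lemma 7(1), $r_\alpha Q_tr_\alpha$ contains $Q_t$. Hence $r_\alpha$ normalizes $Q_t$.

Comparing ranks, we find $t<t'$, separated by $N$ of the subgalleries, with $Q_t=Q_{t'}$. One of these subgalleries has no root in $Y_t\setminus Y'_t$. Each of its roots lies in $Y'_t$ or in $X_{t'}$, so each of its reflections normalizes $Q_t$. These reflections generate $W$. But an irreducible Coxeter group has no nontrivial proper normal parabolic subgroup. ∎

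Cut $\gamma$ from left to right into shortest full subgalleries, followed by a possibly non-full remainder. We call the pieces *rounds* and number them $1,2,\dots$. A round without its last step is not full, so it has diameter at most $2$ in $\Gamma$.

The *level* of a root of $\gamma$ is the number of its round. The level of $c_i$ is that of the $i$-th root, and $c_0$ has level $1$. Let $p(z)$ be the level of $c_{|I(z)|}$. For a chamber on $\gamma$, this is its own level.

The *color* of a root is its $W_0$-orbit. The number of colors is bounded. If $\alpha,\beta$ have the same color, then $r_\alpha r_\beta\in W_0$, so they do not cross. Thus the roots of $\gamma$ of one color form an increasing chain of sets.

**Lemma 10.** *There is a bounded $K$ such that the following hold for all $\gamma,z,z'$.*

1. *Fewer than $N$ roots of level greater than $p(z)+K$ lie in $I(z)$. Fewer than $N$ roots of level less than $p(z)-K$ lie outside $I(z)$.*
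2. *$|p(z)-p(z')|\le K\,d(z,z')$.*
3. *Among any $K$ consecutive rounds one is* tight. *This means that it is full and that, if $j$ is its number, each of its roots contains all $z$ with $p(z)<j-K$ and misses all $z$ with $p(z)>j+K$.*

*Proof.* (1) The number of roots outside $I(z)$ before $c_{|I(z)|}$ equals the number of roots in $I(z)$ after it. If this number is less than $N$, we are done. Otherwise Lemma 9 gives the claim with $K_0=|S|N$ in place of $K$.

(2) Let $d(z,z')=1$. Then $I(z')\setminus I(z)$ belongs to a proper parabolic subgroup. If $p(z')>p(z)+2K_0+2N$, then by (1) this set contains all roots of some full round. This is impossible.

(3) Let $N'$ be $N$ times the number of colors. Consider $2N'$ consecutive full rounds, with numbers $j_0,\dots,j_1$. Look at those of their roots that miss some $z$ with $p(z)<j_0-K_0$. Among the ones of a given color, the last misses such a $z$, and then all of them miss this $z$. By (1) there are fewer than $N$ per color.

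Symmetrically, fewer than $N'$ of the roots contain some $z$ with $p(z)>j_1+K_0$. So one of the rounds has no root of either kind. Take $K=2K_0+2N'+1$. ∎

**Lemma 11.** *Suppose that all but $n$ of the roots in $\Phi(a,b)$ miss some chamber at distance at most $n$ from $a$. Then $d(a,b)$ is bounded.*

*Proof.* Take a minimal gallery from $a$ to $b$. By Lemma 10(2), the roots of a tight round with number greater than $1+K(n+1)$ contain the whole ball of radius $n$ around $a$. So there are at most $n$ such rounds. By Lemma 10(3), the total number of rounds is bounded. ∎

### 6.3 Hyperbolicity and acylindricity

**Proposition 12.** *The graph $\Gamma$ is hyperbolic with a bounded constant, and minimal galleries are at bounded Hausdorff distance from geodesics.*

*Proof.* We verify (H1) for minimal galleries. The first condition holds because residues are convex.

Let $\gamma$ go from $x$ to $y$, and let $\eta$ be a minimal gallery from $x$ to $z$. We show that every chamber $c$ of $\gamma$ up to $c_{|I(z)|}$ is at bounded distance from $\eta$. The remaining chambers are treated in the same way, starting from $y$.

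After moving $c$ back by a bounded distance, either $c=x$, or there is a tight round whose number lies strictly between $p(c)+K$ and $p(z)-K$. Consider the second case. Along $\eta$, the number $|I(\cdot)|$ grows in steps of at most one. So some $e\in\eta$ has $c_{|I(e)|}=c$. The roots of the tight round contain $x,e$ and miss $y,z$.

Let $\alpha\in\Phi(c,e)$, and suppose that $\pm\alpha$ is not a root of $\gamma$. Then $\alpha$ contains $x,y$ and misses $e$, so it misses $z$. Hence it crosses every root of the tight round. By Lemma 8, there are fewer than $N$ such $\alpha$.

All but $2N$ of the other roots in $\Phi(c,e)$ are, up to sign, roots of $\gamma$ with level within $K$ of $p(c)$, by Lemma 10(1). Each of these misses a chamber of $\gamma$ at bounded distance from $c$. Lemma 11 now bounds $d(c,e)$. ∎

**Proposition 13.** *For every $n$ there are bounded $L,N_1$ such that, whenever $d(x,y)\ge L$, the set*
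$$G_n=\{g\in W\mid d(x,gx)\le n,\ d(y,gy)\le n\}$$
*has at most $N_1$ elements.*

*Proof.* Two elements of $G_n$ in the same coset of $W_0$ differ by an element of $G_{2n}\cap W_0$. So it suffices to bound $|G_n\cap W_0|$ for every $n$.

Let $\gamma$ be a minimal gallery from $x$ to $y$. By Proposition 12, each element of $G_{3n}$ moves each chamber of $\gamma$ a bounded distance. Apply Lemma 10(2) to the chambers $g^{-1}c_i$. We obtain a bounded $r$ with the following property.

> $(*)$ Let $\beta$ lie in a tight round more than $r$ levels from both ends of $\gamma$, and let $g\in G_{3n}$. Then $g\beta$ is a root of $\gamma$ whose level is within $r$ of that of $\beta$.

Choose $L$ so large that there are two such rounds more than $4K$ levels apart. The roots of one of them contain a basis of $V$. Hence it suffices to bound, for a single root $\beta$ of this round, the number of roots $g\beta$ with $g\in G_n\cap W_0$.

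Put $k=|S|$, and suppose there are more than $(2r+1)(k+1)$ such roots. Then $k+1$ of them lie in one non-full subgallery. They have the same color, so we can write them as $\beta_0\subsetneq\dots\subsetneq\beta_k$, with $\beta_i=g_i\beta$. Number the roots of $\gamma$ of this color consecutively. Choose $i$ such that the numbers of $\beta_i$ and $\beta_{i+1}$ have the least difference $\tau$, and put $g=g_{i+1}g_i^{-1}\neq1$.

By $(*)$, both $g\beta_0$ and $g\beta_k$ are roots of $\gamma$. Every root nested between two roots of $\gamma$ is a root of $\gamma$. So $g$ shifts the numbers between those of $\beta_0$ and $\beta_k$ by $\tau$. Consequently $\beta_0,g\beta_0,\dots,g^k\beta_0$ all lie in the non-full subgallery.

Let $Q_j$ be the parabolic closure of the reflections of $\beta_0,\dots,g^j\beta_0$. These groups are proper, so $Q_j=Q_{j+1}$ for some $j<k$. This group is infinite, and $g$ normalizes it. Therefore $g$ normalizes the product of its infinite components. By (F3), $g$ stabilizes a proper residue $R$.

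The values of $p$ on $R$ differ by at most $K$. So, for one of our two tight rounds, either all its roots contain $R$ or all of them miss all of $R$. By symmetry, assume the former. Let $\alpha$ be a root of this round. By $(*)$, $g\alpha$ is a root of $\gamma$ of the same color. If $g^{\pm1}\alpha\subsetneq\alpha$, then iteration gives infinitely many roots that contain $R$ and miss $y$. This is impossible, so $g\alpha=\alpha$. These roots span $V$. Thus $g=1$, a contradiction. ∎

### 6.4 Finite subgroups

Let $E\le W$ be finite. An *$E$-chamber* is a chamber $b$ such that $b^{-1}Eb$ lies in a spherical $W_J$.

**Lemma 14.** *If $d(a,ea)\le n$ for all $e\in E$, then $a$ is at bounded distance from an $E$-chamber.*

*Proof.* Let $\xi$ be an interior point of the cone of $a$. The point $\eta=\sum_{e\in E}e\xi$ is fixed by $E$ and lies in the interior of the Tits cone. So every chamber $b$ around $\eta$ is an $E$-chamber. A root in $\Phi(a,b)$ is positive on $\xi$ and nonpositive on $\eta$. Hence it misses some $ea$. Apply Lemma 11. ∎

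**Lemma 15.** *Let $b,b'$ be $E$-chambers. Let $F$ be a test in one variable, of degree at most $n$, with $F(1)\neq0$. Then there is some $z\in W_0$ centralizing $E$ such that $F(z)\ne0$ and $\ell(b'^{-1}zb)$ is bounded.*

*Proof.* Let $U$ be the union of the spherical $W_J$. In the closed cones of $b'$ and $b$, choose $E$-fixed points that are interior to the Tits cone. The segment between them is fixed by $E$. By (F6), it yields a sequence of $E$-chambers from $b'$ to $b$ in which each step is a right multiplication by an element of $U$.

Define the *type* of an $E$-chamber $c$ as $(\mu(c),(c^{-1}ec)_{e\in E})$. The number of types is bounded. The type of $c$ determines whether $cu$ is an $E$-chamber, and it determines the type of $cu$. The chambers with the same type as $b$ are exactly the $zb$, where $z\in W_0$ centralizes $E$.

So an automaton of bounded size over $U$ accepts words representing elements $b'^{-1}zb$, and $z=1$ occurs. Apply Lemma 6. ∎

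### Intermezzo

We have finished with roots. What we keep is that triangles in $\Gamma$ are thin, and that a long segment has few translates running alongside it. The next section turns these two properties into exact equations between words.

## 7 Visibility and compression

**Proposition 16.** *Let $W$ be irreducible and infinite. Consider equations over $W$ in at most $n$ variables, of total length at most $n$, whose coefficients $g$ satisfy $\|g\|\le n$. Let $\sigma$ be a solution, and let $F$ be a test of degree at most $n$ with $F(\sigma)\ne0$. Then some solution $\sigma'$ imitates $\sigma$ and has all $\|\sigma'(X)\|$ bounded.*

Note that the word lengths of the coefficients are not restricted.

### 7.1 The affine case

If $W$ is affine, its proper parabolic subgroups are finite. So the coefficients do have bounded word length. Let $\Lambda$ be the group of translations in $W_0$. It is free abelian and of bounded index. Write $\sigma(X)=t_Xu_X$ with $t_X\in\Lambda$ and $\ell(u_X)$ bounded, and fix the $u_X$. The equations become a linear system over $\mathbb Z$, of bounded size, in the unknowns $t_X$. Its solutions form a computable coset of a lattice, and hence a rational set of tuples. Lemma 6 proves the proposition in this case.

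From now on, $W$ is not affine.

### 7.2 Paths which agree on triangles

A *site* is either a chamber or a finite nonempty set of two-element sets of chambers. Its *points* are the chambers involved, and distances and diameters refer to these points. Sites have finite stabilizers, so $W_0$ acts freely on them. A *path* is a finite sequence of sites, and a bar denotes reversal.

**Lemma 17.** *Let at most $n$ triangles $(u_1,u_2,u_3)\in W^3$ be given. There are paths $P(u,v)$ from $u$ to $v$, for all $u,v\in W$, that do not repeat a site and have the following properties.*

1. *$P(gu,gv)=gP(u,v)$ and $P(v,u)=\overline{P(u,v)}$.*
2. *All sites have bounded diameter. If $d(u,v)\le n$, then $P(u,v)$ has bounded length and diameter.*
3. *For each given triangle, $P(u_i,u_{i+1})=L_iC_i\overline{L_{i+1}}$ for $i\in\mathbb Z/3\mathbb Z$, where each $C_i$ has bounded length and diameter.*

*Proof.* **Constants.** Call a chamber $a$ *near* $(u,v)$ if $\varrho_a(u,v)>\frac14$. By (H2), this implies $(u|v)_a\le r_0$ for a bounded $r_0$. Chambers on a geodesic from $u$ to $v$ satisfy $\varrho_a(u,v)\ge\frac12$. By hyperbolicity there is a bounded $c_0$ such that near chambers $a,a'$ satisfy
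$$d(a,a')\le|d(u,a)-d(u,a')|+c_0.\tag{1}$$
Take integers $L,N_1\geq1$ from Proposition 13 for the parameter $2c_0$, and put $c=L+c_0+2r_0$.

For a pair $m=\{a,b\}$ with $d(a,b)=L$, define its *weight* and its *depth* by
$$\min\{\varrho_a(u,v),\varrho_b(u,v)\}\qquad\text{and}\qquad t(m)=\min\{d(u,a),d(u,b)\}.$$
Consider two translates of $m$ that have weight greater than $\frac14$, the same depth, and the same orientation. By (1), their corresponding points are within $2c_0$ of each other. So at most $2N_1$ translates of $m$ have weight greater than $\frac14$ and a given depth.

Let $q\le3n$ be the number of corners of the triangles. Choose a bounded $C\ge L$ with
$$\frac{4q^2N_1\,e^{-\varepsilon(C-L)}}{1-e^{-\varepsilon}}<\frac14.\tag{2}$$

**Markers.** Consider a corner $u$ with opposite vertices $v,v'$, and put $\kappa=(v|v')_u$. If $\kappa\ge C+6c$, choose a *seed*: a pair at distance $L$ on a geodesic from $u$ to $v$, of depth $\lfloor\kappa-C-6c\rfloor$. A *marker* is a $W$-translate of a seed.

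Let a marker have depth $t\le\kappa-C$ at this corner. Its points $a$ satisfy $(v|v')_a\ge\kappa-t-L$. By the triangle inequality for $\varrho_a$, its weights for $(u,v)$ and $(u,v')$ differ by at most $e^{-\varepsilon(\kappa-t-L)}$. For each $t$, at most $4qN_1$ markers have one of these two weights above $\frac14$.

By (2), the intervals between such pairs of weights do not cover $(\frac14,\frac12)$. Choose $\lambda\in(\frac14,\frac12)$ outside all of them. A marker is *present* for $(u,v)$ if its weight exceeds $\lambda$. At every corner we now have:

> $(**)$ The same markers of depth at most $\kappa-C$ are present for $(u,v)$ and for $(u,v')$. The seed of the corner, if it exists, is among them.

**Ordering.** Fix $u\neq v$. For present markers, write $m\prec m'$ if $\mathrm{diam}(m\cup m')>3c$ and $t(m)<t(m')$. By (1),
$$t(m')-t(m)>3c\ \Longrightarrow\ m\prec m'\ \Longrightarrow\ t(m')-t(m)>2c.$$
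The depth measured from $v$ differs from $d(u,v)-t(m)$ by at most $c$. So exchanging $u$ and $v$ reverses $\prec$. Define the *height*
$$h(m)=|\{m'\mid m'\prec m\}|-|\{m'\mid m\prec m'\}|.$$
If $t(m')-t(m)>3c$, then $h(m')>h(m)$.

Let $P(u,v)$ consist of $u$, then the nonempty level sets of $h$ in increasing order, and then $v$. Let $P(u,u)$ be the trivial path. Properties 1 and 2 follow.

**Agreement.** Consider a corner with a seed. By $(**)$, the height functions of its two sides differ by a constant on the markers of depth at most $\kappa-C-3c$. On either side, every deeper marker is higher than the seed. Hence the two paths agree up to the site that contains the seed. Let $L_i$ be this common part. At a corner without a seed, let $L_i$ be trivial.

The two numbers $\kappa$ at the ends of a side add up to the length of that side. So the two end parts do not overlap in more than a site, and the markers between them have depths in an interval of bounded length. This gives property 3. ∎

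### 7.3 Compressing blocks into letters

We return to Proposition 16. By adding boundedly many variables, we make every equation *triangular*, that is, of the form $XYZ=1$. Coefficients, including $1$, are regarded as *rigid* variables whose values must not change. Apply Lemma 17 to the triangles $(1,\sigma(X),\sigma(XY))$, and put $P_X=P(1,\sigma(X))$.

A *position* is an occurrence of a site in one of the paths $P_X$. Each $L_i$ identifies an end segment of one such path with an end segment of another, by means of an element of $W$. Let $\equiv$ be the equivalence relation on positions generated by these identifications.

A position is *visible* if it is an endpoint of its path, lies on some $C_i$ (endpoints included), or lies on the path of a rigid variable. The number of visible positions is bounded. Cut the paths at all positions equivalent to a visible one. We call the pieces *blocks*. The identifications map blocks to blocks.

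**Lemma 18.** *The blocks lie in boundedly many $W$-orbits.*

*Proof.* Take an endpoint of a block and a shortest chain of identifications leading from it to a visible position. The ends of identified segments are visible. So each earlier position of the chain is interior to the segment that is used next. The whole block therefore travels along the chain. Thus, up to reversal, it is a translate of a block with a visible endpoint. ∎

We remember only the pair $(s,s')$ of end sites of a block. Let $A$ be the set of $W_0$-orbits of all $W$-translates of these pairs and of their reversals. This alphabet has bounded size, it carries an action of $H$, and reversal is an involution on it. The involution has no fixed point, since $s\neq s'$ and $W_0$ is torsion-free.

Each letter has a *source* and a *target*, which are $W_0$-orbits of sites. A word is *composable* if the target of each letter is the source of the next. Each $P_X$ is now compressed into a composable word $w_X\in A^*$.

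### 7.4 The twisted system

For each equation $XYZ=1$, put $\varphi=\mu\sigma(X)$ and $\psi=\mu\sigma(XY)$. Lemma 17 gives
$$w_X=L_1C_1\overline{L_2},\qquad\varphi(w_Y)=L_2C_2\overline{L_3},\qquad\psi(w_Z)=L_3C_3\overline{L_1}.\tag{3}$$
We read (3) as twisted equations. The words $C_i$, and the $w_X$ for rigid $X$, are constants. The $L_i$ and the other $w_X$ are unknowns. Each unknown is constrained to be composable, with the same source and target as its present value. This twisted system has bounded size.

An *interpretation* assigns to each letter $a$ and each site $s$ in its source a site $s\cdot a$ in its target, such that
$$(s\cdot a)\cdot\bar a=s\qquad\text{and}\qquad(gs)\cdot\mu(g)(a)=g(s\cdot a)\quad\text{for all }g\in W.$$
It extends to composable words. The *original* interpretation is given by $s\cdot a=s'$ for $(s,s')\in a$. An interpretation is *admissible* if it agrees with the original one on all letters that occur in the constants.

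**Lemma 19** (Soundness). *Take any solution $(w'_X,L'_i)$ of the twisted system and any admissible interpretation. Then $\sigma'(X)=1\cdot w'_X$ solves the equations over $W$, and $\mu\sigma'=\mu\sigma$.*

*Proof.* The target constraint says that $\sigma'(X)$ is a chamber in $W_0\sigma(X)$. Rigid variables keep their values. By equivariance,
$$\sigma'(XYZ)=1\cdot w'_X\,\varphi(w'_Y)\,\psi(w'_Z)=1\cdot L'_1C_1C_2C_3\overline{L'_1}.$$
The word $C_1C_2C_3$ leads one site of its source back to itself. By $W_0$-equivariance, it does so for every site of its source. So the right-hand side is $1$. ∎

Choose a representative in each $W_0$-orbit of sites, with $1$ representing its own orbit. For a letter $a$ whose source and target have representatives $s,s'$, define $\omega(a)\in W_0$ by $s\cdot a=\omega(a)s'$. Extend $\omega$ to a monoid homomorphism on $A^*$. Then $\sigma'(X)=\omega(w'_X)u_X$, where $u_X$ represents $W_0\sigma(X)$.

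So $F(\sigma')$ is a polynomial of bounded degree in the matrices $\omega(w_X')$. We apply Theorem 1 and Lemma 6 to the original interpretation. They give a solution in which all words $w'_X$ have bounded length and $F(\sigma')\ne0$. We fix this solution.

### 7.5 Shortening the remaining letters

The letters that occur in constants stand for pairs of bounded diameter. So do their translates and reversals. Any other letter may still stand for a very distant pair $(s,s')$. We change the interpretation on these letters, one orbit under $H$ and reversal at a time.

Let $\hat E$ be the finite group that stabilizes $\{s,s'\}$, and let $E$ be the subgroup that fixes both sites. For $z\in W_0$ centralizing $E$, define the pair
$$(s_z,s'_z)=\begin{cases}(zs,\ s')&\text{if }\hat E=E,\\ (zs,\ \iota zs)&\text{if }\hat E\neq E,\text{ for a fixed }\iota\in\hat E\setminus E.\end{cases}$$
The group $E$ fixes both new sites. In the second case, $\iota$ exchanges them. Moreover, $s_z\in W_0s$ and $s'_z\in W_0s'$. Hence replacing every translate $g(s,s')$ by $g(s_z,s'_z)$, and likewise for the reversals, gives a well-defined admissible interpretation.

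For $z=1$ nothing changes. Each changed value $\omega(a)$ is a product of bounded length in $z^{\pm1}$ and fixed elements of $W$. Since the words $w'_X$ have bounded length, $F(\sigma')$ becomes a test $F'(z)$ of bounded degree with $F'(1)\neq0$.

Sites have bounded diameter. So Lemma 14 gives an $E$-chamber $b$ at bounded distance from $s$. If $\hat E=E$, it also gives an $E$-chamber $b'$ at bounded distance from $s'$. Otherwise, let $b'$ be any $\hat E$-chamber, and note that $d(b',\iota b')\le1$.

Lemma 15 provides $z$ with $F'(z)\neq0$ and with $zb$ at bounded distance from $b'$. In both cases, $s_z$ and $s'_z$ are now at bounded distance from $b'$.

After boundedly many such changes, every letter stands for a pair of bounded diameter. Thus all $\|\sigma'(X)\|$ are bounded. By Lemma 19, $\sigma'$ is a solution that imitates $\sigma$. This proves Proposition 16. ∎

## 8 Elimination of all variables with support $T$

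Now $W$ is arbitrary again. Let $T\subseteq S$ be connected and not spherical, and put $W^T=W_T\times W_{T^\perp}$. We call an element *low* if it lies in some $W_J$ with $T\not\subseteq J$.

We first record how $\pi=\pi_T$ acts on residues. Let $u,v\in wW_J$. By (F5), the roots separating $\pi(u)$ from $\pi(v)$ belong to $W_T\cap wW_Jw^{-1}$. So $\|\pi(u)^{-1}\pi(v)\|_T\le1$ unless $W_T\subseteq wW_Jw^{-1}$. By (F1) and (F3), this inclusion forces $T\subseteq J$ and $w\in W^TW_J$. We obtain:

> $(\dagger)$ The image $\pi(wW_J)$ has $\|\cdot\|_T$-diameter at most $1$ if $T\not\subseteq J$. The same holds for $\pi(wW^T)$ if $w\notin W^T$.

**Lemma 20.** *Let $U=g_0Y_1g_1\cdots Y_mg_m$. Here each $g_j$ is a product of low elements, and each $Y_j$ is a nonempty word in variables ranging over $W_T$, their inverses, and coefficients $a\in W_T$ with $\|a\|_T\le n$. Suppose that $U$ has at most $n$ factors in total and that $\sigma(U)=1$.*

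*Then $\sigma$ solves a set of equations over $W_T$ such that every solution of this set in $W_T$ also satisfies $U=1$. The total length of the set is bounded, and so is $\|a\|_T$ for each of its coefficients $a$.*

*Proof.* We use induction on $m$. The case $m=0$ needs no equation. Each step below increases $n$ by a bounded amount.

Suppose first that $g_j\in W^T$ for some $0<j<m$. Write $g_j=ab$ with $a\in W_T$ and $b\in W_{T^\perp}$. Then $b$ is low, and $\|a\|_T=\|\pi(g_j)\|_T\le n$ by $(\dagger)$. Replace $Y_jg_jY_{j+1}$ by $(Y_jaY_{j+1})b$. This is valid for all values of the variables, and it lowers $m$.

Otherwise we claim that $\|\sigma(Y_i)\|_T\le n+1$ for some $i$. Read $\sigma(U)$ as a closed walk in $W$. The step $\sigma(Y_j)$ starts at $p_j=\sigma(g_0Y_1\cdots g_{j-1})$ and stays inside the coset $p_jW^T$.

- If these cosets are pairwise distinct, take $i=1$ and consider the whole walk.
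- If not, choose $j<j'$ with $p_jW^T=p_{j'}W^T$ and $j'-j$ minimal. Then $j'>j+1$, because $g_j\notin W^T$. Take $i=j+1$, and consider the part of the walk from $p_j\sigma(Y_j)$ to $p_{j'}$.

Apply $w\mapsto\pi(p_i^{-1}w)$ to the chosen walk. The step $\sigma(Y_i)$ is preserved. By $(\dagger)$, every other step gets length at most $1$, and the two endpoints get distance at most $1$. This proves the claim.

Now add the equation $Y_i=\sigma(Y_i)$. In $U$, replace $Y_i$ by its value, which is a product of at most $n+1$ low elements. This lowers $m$. ∎

## 9 The proof of Theorem 3

As in [15], fix a linear order on the subsets of $S$ in which smaller sets come first. We use induction on the largest support $T$ that occurs in the system. If $|T|\le1$, then all values have length at most $1$.

Let $|T|\ge2$. We first find a solution that imitates $\sigma$ and in which $\|\sigma(X)\|_T$ is bounded for every variable $X$ of support $T$. If $T$ is disconnected or spherical, then $\sigma$ itself will do.

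Otherwise, freeze the values of all variables whose support is not $T$. These values are low, by the choice of $T$. Apply Lemma 20 to every relator. We obtain equations over $W_T$ of bounded total length, whose coefficients are bounded with respect to $\|\cdot\|_T$. After freezing, $F$ is a test in the variables of support $T$ alone. Proposition 16 provides the required values. By Lemma 20, they satisfy all original relators together with the frozen values.

Each variable $X$ of support $T$ now has a value that is a product of boundedly many elements of groups $W_J$ with $J\subsetneq T$. Replace $X$ by a corresponding product of fresh variables with these supports, both in the relators and in $F$. The new system has bounded size, the new test has bounded degree, and all supports come before $T$.

By induction, the present solution of the new system is imitated by one of bounded word length. Multiplying out gives a solution of the original system that has bounded word length and imitates $\sigma$. There are at most $2^{|S|}$ stages, and each changes the bound by a computable function. This proves Theorem 3. ∎

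## 10 Conclusion and outlook

The existential theory of a Coxeter group is decidable for every Coxeter matrix. Two properties of these groups carry the proof. Differences of nested roots have parabolic stabilizers, which makes the graph of proper residues hyperbolic. Linearity lets us keep track of inequations by a single polynomial.

In the right-angled case, [15] obtains more: a space bound, an EDT0L description of all solutions, and a test for finiteness of the solution set. We prove none of these for general Coxeter groups. Our bound uses Hilbert's basis theorem at every stage, and we make no claim about its growth. A natural next question is whether satisfiability in a fixed Coxeter group lies in PSPACE.
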